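\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\title{Free Burnside groups of large odd exponent are sofic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\begin{abstract}
We show that for every large enough odd $n$ the free Burnside groups $B(m,n)$ are locally embeddable into finite groups, and in particular sofic. For these exponents, this answers a question of Weiss. The result follows from a geometric one: all the hyperbolic groups that approximate $B(m,n)$ in the construction of Delzant and Gromov act properly and cocompactly on CAT(0) cube complexes, once the parameters of the construction are suitably chosen.
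\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

How well can an infinite group of bounded exponent be approximated by finite groups? The basic case is the free Burnside group $B(m,n)=F_m/F_m^n$, where $F_m$ is free of rank $m\geq2$ and $G^n$ denotes the subgroup of a group $G$ generated by all $n$-th powers. For large odd $n$ this group is infinite by the theorem of Novikov--Adian~\cite{NA}, yet it has only finitely many finite quotients by Zelmanov's solution of the restricted Burnside problem~\cite{Zel}. It is thus very far from residually finite, and is a natural test case for weaker kinds of approximation. In the paper that gave sofic groups their name, Weiss~\cite{Weiss} asked whether free Burnside groups are sofic; see also \cite{Pestov} and \cite[Section 5.5]{GKL}.

For large odd $n$ the group $B(m,n)$ is a direct limit of hyperbolic groups, so a positive answer would follow if all hyperbolic groups were residually finite, or just sofic. Recent preprints of OpenAI~\cite{OAI} and Sandhu--Thom~\cite{ST} give counterexamples to both statements. Moreover, if $G$ is a torsion-free non-sofic hyperbolic group, then $G/G^n$ is non-sofic for large odd $n$, because these quotients converge to $G$ as marked groups~\cite{Ol}. So a positive answer has to use more about $F_m$ than its hyperbolicity.

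In this paper we give such an answer, in a strong form.

\begin{definition}[\cite{VG}]
A group $G$ is \emph{locally embeddable into finite groups (LEF)} if for every finite $A\subset G$ there is an injective map $\iota$ from $A$ to a finite group such that $\iota(ab)=\iota(a)\iota(b)$ whenever $a,b,ab\in A$.
\end{definition}

Soficity asks only for approximately multiplicative maps to finite symmetric groups, and every LEF group is sofic~\cite{Pestov}.

\begin{theorem}\label{thm:main}
There exists $n_0$ such that for every odd $n\geq n_0$ and every $m\geq2$ the free Burnside group $B(m,n)$ is LEF. In particular, it is sofic.
\end{theorem}

In other words, finitely many instances of the law $x^n=1$ never force, in finite groups, a relation that fails in $B(m,n)$. All instances together do, by Zelmanov's theorem. The standard consequences of soficity \cite{Weiss,ES,Pestov} give the following.

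\begin{corollary}
For $m,n$ as above, $B(m,n)$ satisfies Gottschalk's surjunctivity conjecture and Kaplansky's direct finiteness conjecture over every field, and its von Neumann algebra is Connes embeddable.
\end{corollary}

The finite groups come from Agol's theorem.

\begin{theorem}[{\cite[Theorem 1.1, Corollary 1.2]{Agol}}]\label{thm:agol}
A non-elementary hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex is virtually special. In particular it is residually finite, and it has a finite index subgroup that maps onto $F_2$.
\end{theorem}

We apply it to the sequence of groups that Delzant--Gromov~\cite{DG} and Coulon~\cite{Cou} use to prove that $B(m,n)$ is infinite. Our work lies in showing that this is possible.

\begin{theorem}\label{thm:cubulated}
There exists $n_0$ such that for every odd $n\geq n_0$ and every $m\geq2$ the group $B(m,n)$ is the direct limit of a sequence of epimorphisms
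\[
F_m=G_0\to G_1\to G_2\to\cdots
\]
of non-elementary hyperbolic groups, each of which acts properly and cocompactly on a CAT(0) cube complex.
\end{theorem}

Theorem~\ref{thm:main} follows at once. Lift a finite set $A\subset B(m,n)$ to $F_m$. The finitely many relations $ab=c$ between elements of $A$ hold in some $G_k$, and by Theorem~\ref{thm:agol} the lifts remain distinct in a finite quotient of $G_k$.

Theorem~\ref{thm:cubulated} also bears on the random triangular $n$-periodic groups of Gruber--Mackay~\cite{GM}, which were our starting point. At densities between $\frac13$ and $0.383$ and for large $n$, these are asymptotically almost surely infinite groups with property (T). To tell them apart from free Burnside groups, Gruber and Mackay use a theorem of Osajda~\cite{Osajda} that requires $n$ to be composite. This restriction can be dropped. Indeed, a group with (T) is a quotient of a finitely presented group with (T) \cite[Theorem 6.7]{Shalom}, so if $B(m,n)$ had (T) then so would some $G_k$, contrary to Theorem~\ref{thm:agol}.

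\medskip

To cubulate $G_{k+1}$ we join up walls of $G_k$ across the new relators. This idea goes back to Wise~\cite{Wise04}, and the freedom to choose how a wall crosses a relator was exploited by Mackay--Przytycki~\cite{MP}. Wise's malnormal special quotient theorem~\cite{Wise21} also produces cubulated quotients by high powers, but its exponents depend on the group and on the relators. Here a single exponent has to serve for all $k$.

The obstacle is that a wall can be continued across a relator $h^n$ only if it does not follow the axis of $h$ for too long. Continuing walls by a fixed rule creates periodic lines in them, and these lines may be axes of relators at a later stage. We therefore let a wall cross each relator at one of two angles, and choose the angles so that no pattern repeats many times. As in \cite{GM}, the bounds must not depend on the size of balls, which is uncontrolled as $k\to\infty$. The choice must also be invariant under a cocompact group. In Section~\ref{sec-colour} we show that such choices exist, by arranging the constraints into a forest. Section~\ref{sec-cones} recalls the construction of the groups $G_k$, and in Section~\ref{sec-walls} we build the walls and prove Theorem~\ref{thm:cubulated}.

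\medskip

We use that $n$ is odd through the fact that elementary subgroups of $G_k$ are cyclic, and walls are of no use in groups with property (T). This leaves the following open.

\begin{question}
Is $B(m,n)$ sofic for large even $n$? Are the infinite random triangular $n$-periodic groups at densities above $\frac13$ sofic?
\end{question}

\section{Non-repetitive colourings}\label{sec-colour}

In this section $T$ is a countable tree, not necessarily locally finite, with set of unoriented edges $E$. A \emph{path} is a sequence $(e_0,\dots,e_{N+1})$ of edges traversed consecutively without backtracking. A \emph{colouring} is a map $\theta:E\to\{0,1\}$.

\begin{definition}\label{def:label}
A \emph{labelling} of $T$ assigns a letter $\ell(e,e',e'')$ to each path with three edges, in such a way that
\begin{enumerate}
\item[(L1)] $e$, $e'$ and $\ell(e,e',e'')$ determine $e''$, and
\item[(L2)] $\ell(e,e',e'')$ determines $\ell(e'',e',e)$.
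\end{enumerate}
The \emph{word} of a path $(e_0,\dots,e_{N+1})$ is $\ell_1\cdots\ell_N$, where $\ell_i=\ell(e_{i-1},e_i,e_{i+1})$. The path is \emph{repetitive} for a colouring $\theta$ if the sequence $(\ell_i,\theta(e_i))_{1\leq i\leq N}$ has a period $p$ with $1\leq p\leq N/12$.
\end{definition}

\begin{proposition}\label{prop:colour}
Let a finitely generated free group $\Gamma$ act on $T$ preserving a labelling, and suppose that the action on $E$ is free with finitely many orbits. Let $\cP$ be a finite union of $\Gamma$-orbits of paths. Then there is a colouring, invariant under a finite index subgroup of $\Gamma$, for which no path in $\cP$ is repetitive.
\end{proposition}

What matters is that the number of colours and the exponent $12$ are absolute. The local lemma, as used for non-repetitive colourings in \cite{AGHR}, gives bounds that depend on the degree.

A non-empty word is \emph{primitive} if it is not a proper power, and a \emph{cube} is a non-empty word of the form $x^3$. We use two classical facts~\cite{Lothaire}. By Thue's theorem there is a bi-infinite binary sequence containing no cube. By the Fine--Wilf theorem, a word of length at least $p+p'$ with periods $p$ and $p'$ has period $\gcd(p,p')$.

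The next lemma is a simple case of a theorem of Mignosi--Restivo--Salemi~\cite{MRS}. Our use of it was suggested by the role of Lyndon words in \cite{Runs}.

\begin{lemma}\label{lem:special}
Every primitive word has a cyclic conjugate $x$ such that no proper prefix of $x^3$ is a cube.
\end{lemma}

\begin{proof}
Let the word have length $r$, and repeat it to get a bi-infinite word. Let $p(i)\leq r$ be the least length of a word whose cube starts at position $i$. Choose $i$ with $p=p(i)$ maximal, and let $x^3$, $|x|=p$, be the corresponding cube. By the definition of $p(i)$, the word $x$ is primitive.

The word $x^2$ starts at $i+p$. Suppose that $p'=p(i+p)<p$. If $3p'\leq2p$, then a cube of length $3p'$ is a prefix of $x^2$, so it also starts at $i$, which is impossible. Otherwise $x^2$ has periods $p$ and $p'$, and the Fine--Wilf theorem contradicts the primitivity of $x$. So $p(i+p)=p$, and $x^3$ starts at $i+p$. By induction the infinite word $x^\infty$ starts at $i$, whence $p=r$.
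\end{proof}

From each conjugacy class of primitive words choose one $x$ as in Lemma~\ref{lem:special}, and call it \emph{special}. We take the alphabet to consist of the letters that occur in $T$. By (L2), reversal of paths induces an involution of this alphabet. Write $w^*$ for the word obtained by reading $w$ backwards and applying the involution.

The cyclic conjugates of a primitive word are distinct. So for special $x$ there is exactly one prefix $w(x)$ of $x^\infty$ such that
\[
8|x|\leq|w(x)|<9|x|
\]
and $w(x)^*$ begins with a special word $y$ of length $|x|$. Note that then $w(x)^*=w(y)$. A \emph{link} is a path whose word is some $w(x)$. The reverse of a link is a link, and we identify the two.

\begin{lemma}\label{lem:forest}
The graph with vertex set $E$ in which the first and last edges of every link are joined is a forest.
\end{lemma}

\begin{proof}
Suppose it contains a cycle. Fix a root of $T$, and let $e\in E$ be a member of the cycle that is farthest from the root. Two different links of the cycle have $e$ as an end. Orient them to start with $e$, and let their words be $w(x)$ and $w(x')$.

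A path in $T$ first moves towards the root and then away from it. The last edge of either link is no farther from the root than $e$, so at least half of its edges move towards the root. Let $z$ be the word of the path from $e$ to the root. Since $\frac12(8|x|+2)-2\geq3|x|$, the word $x^3$ is a prefix of $z$, and likewise so is $(x')^3$. As $x$ and $x'$ are special, $x=x'$. The two links now have the same word and the same first two edges. By (L1) they coincide, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:colour}]
We first find a random colouring, and then make it periodic.

\medskip
\noindent{\bf An invariant random colouring.}
Consider a link with word $w(x)$. By (L1) and (L2), at each end there is at most one way to prolong it by $|x|$ edges so that its word keeps the period $|x|$. When this is possible, sliding the link by $|x|$ edges gives another link, which we call a neighbour of the first. This partitions the links into \emph{chains}. Each chain is indexed by an interval of $\Z$, uniquely up to translation and reflection.

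The cube-free sequences in $\{0,1\}^{\Z}$ form a non-empty compact set. The infinite dihedral group is amenable, so this set carries a probability measure invariant under translations and reflections. Sample from it independently for each chain, to get a value $z(L)\in\{0,1\}$ for every link $L$. By Lemma~\ref{lem:forest} the equations
\[
\theta(e)+\theta(e')=z(L) \pmod 2,\qquad L\text{ a link with ends }e,e',
\]
have exactly two solutions on each component of the forest. Choose one of them uniformly, independently for each component. The law of the resulting colouring $\theta$ is $\Gamma$-invariant.

Suppose that $(e_0,\dots,e_{N+1})$ is repetitive for $\theta$, with period $p$. Write $\ell_1\cdots\ell_p$ as the $q$-th power of a primitive word of length $r$. Its special conjugate $x$ starts at $\ell_{i+1}$ for some $1\leq i\leq r$. For $0\leq j<3q$, the subpaths from $e_{i+jr}$ to $e_{i+jr+|w(x)|+1}$ are consecutive links of a chain. All these indices lie between $1$ and $3p+9r\leq N$. So the values of $z$ on these $3q$ links have period $q$, and form a cube. This is impossible, hence no path is repetitive for $\theta$.

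\medskip
\noindent{\bf A periodic colouring.}
We use an argument of Bowen~\cite{Bowen}. Let $E_0$ be a set of orbit representatives in $E$, and view colourings as maps $\Gamma\to\{0,1\}^{E_0}$. Fix a basis of $\Gamma$, and a ball $B$ about the identity such that every path in $\cP$ has a translate in $BE_0$. The \emph{pattern} of a colouring $\theta$ at $g$ is the map $b\mapsto\theta(gb)$ on $B$. It suffices to find a colouring with finite orbit all of whose patterns occur with positive probability in our random colouring.

Let $M(P)$ be the probability of the pattern $P$ at $1$. For a basis element $s$, let $M_s(P,Q)$ be the probability of $P$ at $1$ and $Q$ at $s$. By invariance,
\[
\sum_QM_s(P,Q)=M(P)=\sum_QM_s(Q,P).
\]
This is a finite homogeneous linear system with integer coefficients. We may therefore replace our solution by one in non-negative integers with the same support. Take a finite set $\Omega$ and patterns $P_\omega$, $\omega\in\Omega$, with each $P$ occurring $M(P)$ times. For each $s$ choose a permutation of $\Omega$ that sends exactly $M_s(P,Q)$ points with pattern $P$ to points with pattern $Q$. This defines a right action of $\Gamma$ on $\Omega$.

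If $s$ is a basis element or its inverse and $b,sb\in B$, then $P_\omega(sb)=P_{\omega s}(b)$. By induction on length, $P_\omega(b)=P_{\omega b}(1)$ for all $b\in B$. Fix $\omega$ and set $\theta(g)=P_{\omega g}(1)$. The pattern of $\theta$ at $g$ is $P_{\omega g}$, and $\theta$ is invariant under the stabiliser of $\omega$.
\end{proof}

\section{Cones and periodic quotients}\label{sec-cones}

We recall the construction of \cite{DG} in the form given by Coulon~\cite{Cou}. We write $|x-y|$ for distances and $(x|y)_z$ for Gromov products, and use the four-point definition of hyperbolicity. The stable translation length of an isometry $g$ is $\|g\|$.

Let $h$ be a loxodromic isometry of a proper geodesic $\delta$-hyperbolic space. Its \emph{cylinder} $Y$ is the set of points within $10\delta$ of some geodesic line joining the fixed points of $h$. We call these fixed points the \emph{ends} of $Y$. The cylinder is path connected, and its length metric satisfies $|y-y'|_Y\leq|y-y'|+8\delta$.

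The \emph{cone} of radius $\rho$ over $Y$ is $Y\times[0,\rho]$ with $Y\times\{0\}$ collapsed to the \emph{apex} $v_Y$. Its metric is given by
\[
\cosh|(y,r)-(y',r')|=\cosh r\cosh r'-\sinh r\sinh r'\cos\min\Bigl\{\pi,\frac{|y-y'|_Y}{\sinh\rho}\Bigr\}.
\]
We identify $Y$ with the \emph{rim} $Y\times\{\rho\}$. In the cone, two points of the rim are at distance $\mu(|y-y'|_Y)$. The function $\mu$ is concave and non-decreasing, satisfies $\mu(s)\leq s$, equals $2\rho$ for $s\geq\pi\sinh\rho$, and satisfies
\begin{equation}\label{eq:mu}
s\leq\pi\sinh(\mu(s)/2)\qquad\text{for }0\leq s\leq\pi\sinh\rho.
\end{equation}
In particular $\mu(s)\geq\frac12\min\{s,1\}$ when $\rho\geq1$.

Given a family $\cY$ of cylinders in a space $X$, the \emph{cone-off} $\dot X$ is obtained by attaching the cone over each $Y\in\cY$ along its rim. Its metric is the infimum of the lengths of finite chains whose steps lie in $X$ or in a single cone. For $x,x'\in X$ we have
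\begin{equation}\label{eq:coneoff}
\mu(|x-x'|)\leq|x-x'|_{\dot X}\leq|x-x'|.
\end{equation}

\begin{theorem}[{\cite{DG}, \cite[Section 7.1]{Cou}}]\label{thm:DG}
There is $\delta>0$ such that for every large enough $\rho$ there are arbitrarily small $\lambda>0$, and for each of these an integer $n_0$, with the following property. For $m\geq2$ and odd $n\geq n_0$, the group $B(m,n)$ is the direct limit of a sequence $F_m=G_0\to G_1\to\cdots$ of non-elementary groups. Each $G_k$ acts properly and cocompactly by isometries on a proper geodesic $\delta$-hyperbolic space $X_k$, and $X_0$ is a rescaled Cayley tree.

Moreover, let $\cY$ be the family of cylinders of the loxodromic elements of $G_k$ that are not proper powers and have translation length at most $1000\delta$ in $X_k$. Let $X$ be $X_k$ with its metric multiplied by $\lambda$, and let $\dot X$ be the cone-off of radius $\rho$ of $X$ along $\cY$. Then:
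\begin{enumerate}
\item for $Y\in\cY$ the group $\Stab(Y)$ is infinite cyclic, and a generator $h_Y$ satisfies $n\|h_Y\|\geq100\sinh\rho$ in $X$;
\item $G_{k+1}=G_k/K$ and $X_{k+1}=\dot X/K$, where $K=\langle h_Y^n:Y\in\cY\rangle$;
\item $K\cap\Stab(Y)=\langle h_Y^n\rangle$ for every $Y\in\cY$;
\item $|\kappa x-x|_{\dot X}\geq\rho/5$ for all $x\in X$ and $\kappa\in K\setminus\{1\}$.
\end{enumerate}
\end{theorem}

The sequence is obtained by iterating \cite[Proposition 7.1]{Cou}. Items (3) and (4) belong to the small cancellation theorem \cite[Proposition 3.15, Theorem 6.11]{Cou}; see also the summary in \cite[Theorem 4.12]{CSW}. That theorem holds for every large radius $\rho$, with $\delta$ independent of $\rho$. The iteration involves an auxiliary integer $n_1\leq n$, which may be any large enough number. The factor $\lambda$ tends to $0$ as $n_1\to\infty$, and the stable lengths of loxodromic elements have a positive lower bound depending only on $\rho$ and $n_1$. Taking first $n_1$ and then $n_0$ large gives the form stated above.

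\medskip
\noindent{\bf Conventions on constants.}
We write $O(s)$ for a quantity bounded in absolute value by $Cs$, where $C$ depends only on $\delta$. A \emph{uniform quasi-geodesic} is one whose constants are $O(1)$. Only finitely many such constants $C$ occur below. We fix $\rho$ much larger than all of them, then $\lambda$ so small that every term $O(\lambda\rho)$ is less than $1/100$, and then $n_0$ as in Theorem~\ref{thm:DG}.

We freely use the stability of quasi-geodesics and its local-to-global version \cite[Chapitre 3]{CDP}. For example, on two uniform quasi-geodesics with the same endpoints, points at equal distances from one endpoint are $O(1)$ apart. We fix $D=O(1)$ so that the following standard facts hold in every $X_k$.
\begin{enumerate}
\item[(H1)] Let $\gamma,\gamma'$ be geodesics defined on $[a,b]$ and $[a',b']$, whose corresponding endpoints are at most $d$ apart. Then there is $\tau\in\R$ with $|\gamma(s)-\gamma'(s+\tau)|\leq D$ for all $s\in[a,b]$ outside an $O(d+1)$-neighbourhood of $\{a,b\}$.
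\item[(H2)] Let $g$ be loxodromic with cylinder $Y$. Let $\gamma$ be a geodesic whose endpoints $w,w'$ have nearest point projections to $Y$ at distance $l$. Then $z\mapsto|z-w|-|z-w'|$ varies by at most $2l+O(1)$ on $Y$. Also, after possibly inverting $g$, there is an interval $I$ of length at least $l-O(1)$ such that $|g\gamma(s)-\gamma(s+\|g\|)|\leq D$ whenever $s$ and $s+\|g\|$ lie in $I$.
\end{enumerate}

\medskip
\noindent{\bf One step of the construction.}
Fix $k$, let $X,\cY,K$ be as in Theorem~\ref{thm:DG}, and write $G=G_k$, $\bar G=G_{k+1}$ and $\bar X=X_{k+1}$. Bars denote images in $\bar G$ or $\bar X$. Distances and stable lengths without bars are taken in the rescaled space $X$.

Each $Y\in\cY$ lies within $O(\lambda)$ of a geodesic line, and $h_Y$ moves its points by $O(\lambda)$. By properness, only finitely many members of $\cY$ meet a given bounded set. Since $\Stab(Y)$ is abelian, we can choose the generators so that $h_{gY}=gh_Yg^{-1}$ for all $g\in G$. We orient $Y$ in the direction of $h_Y$. Put $\Lambda=10\sinh\rho$, and let $t_Y$ be the least positive power of $h_Y$ with $\|t_Y\|\geq\Lambda$. Thus
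\[
t_{gY}=gt_Yg^{-1},\qquad \Lambda\leq\|t_Y\|\leq\Lambda+1,\qquad\|h_Y^n\|\geq10\Lambda.
\]

By the definition of the metric, the image of a point $(y,r)$ of the cone over $Y$ is at distance $r$ from $\bar v_Y$. Points outside the image of this cone are at distance at least $\rho$ from $\bar v_Y$. Distinct apices of $\bar X$ are at least $2\rho$ apart. The stabiliser of $\bar v_Y$ is $\langle\bar h_Y\rangle$, of order $n$.

\begin{lemma}\label{lem:cones}
\begin{enumerate}
\item The map $\dot X\to\bar X$ preserves distances on every ball of radius $\rho/50$ centred in $X$.
\item Let $(x_i),(y_i)$ be finite sequences in $X$ such that $|x_i-x_{i+1}|$, $|y_i-y_{i+1}|$ and $|\bar x_i-\bar y_i|$ are all $O(1)$. Then there is $\kappa\in K$ with $|\kappa x_i-y_i|=O(1)$ for all $i$. If $x_0=y_0$, then $\kappa=1$.
\item Let $y,y'\in Y\in\cY$ satisfy $|h_Y^{ni}y-y'|\geq\pi\sinh\rho$ for all $i\in\Z$. Then the radii from $\bar y$ to $\bar v_Y$ and from $\bar v_Y$ to $\bar y'$ form a $\rho/3$-local geodesic, and $|\bar y-\bar y'|\geq2\rho-O(1)$. This applies to $y'=t_Y^jy$ with $1\leq|j|\leq4$, and to $y'=h_Y^jy$ with $n/3\leq j\leq2n/3$.
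\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Theorem~\ref{thm:DG}(4) and the triangle inequality.

For (2), choose $\kappa_i\in K$ with $|\kappa_ix_i-y_i|_{\dot X}=O(1)$. By \eqref{eq:mu} and \eqref{eq:coneoff}, also $|\kappa_ix_i-y_i|=O(1)$. So $\kappa_i^{-1}\kappa_{i+1}$ moves $x_i$ by $O(1)$, and is trivial by Theorem~\ref{thm:DG}(4). If $x_0=y_0$, then $\kappa_0$ is trivial for the same reason.

For (3), let $z=(y,r)$ and $z'=(y',r')$ with $r,r'\leq\rho/3$, and let $\kappa\in K$. A chain from $\kappa z$ to $z'$ that meets $X$ has length at least $4\rho/3$. Any other chain stays in one cone. In that case $\kappa\in\langle h_Y^n\rangle$, and the chain has length at least $r+r'$ by the formula for the cone metric. Hence $|\bar z-\bar z'|=r+r'$, so the radii form a local geodesic. Taking $r=r'=\rho/3$ and applying the four-point inequality twice gives $(\bar y|\bar y')_{\bar v_Y}\leq2\delta$. The last sentence holds because every isometry $g$ moves every point by at least $\|g\|$.
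\end{proof}

\section{Aperiodic walls}\label{sec-walls}

We now show that each $X_k$ has many walls, and that these can be kept from following periodic lines.

\begin{definition}\label{def:wall}
A \emph{wall} in $X_k$ is a triple $(W,f,H)$ where
\begin{itemize}
\item $W\subset X_k$ is non-empty and quasi-convex,
\item $f:X_k\to\Z/2$ is constant along every path that misses $W$, and
\item $H\leq G_k$ is a finitely generated free group, possibly trivial, that preserves $W$ and $f$ and acts coboundedly on $W$.
\end{itemize}
If $\xi\in\partial X_k$ is not a limit point of $W$, then $f$ has a constant value $f(\xi)$ near $\xi$. The wall \emph{separates} $\xi,\eta\in\partial X_k$ if neither is a limit point of $W$ and $f(\xi)\neq f(\eta)$.
\end{definition}

We often denote the wall just by $W$. Its translate by $g$ is $(gW,f\circ g^{-1},gHg^{-1})$. No uniformity is required of the quasi-convexity or coboundedness constants. The only quantitative condition is the following one.

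\begin{definition}\label{def:aperiodic}
A geodesic $\gamma$ in $X_k$ has a \emph{repetition of period $\tau$} if there are $g\in G_k$ and a parameter interval $[a,b]$ with $b-a\geq20\tau+100\rho$ such that
\[
|g\gamma(s)-\gamma(s+\tau)|\leq D\qquad\text{for all }s\in[a,b-\tau].
\]
A wall $W$ is \emph{$R$-aperiodic} if no geodesic with endpoints in $W$ has a repetition of period $\tau\in[\rho,R]$.
\end{definition}

\begin{proposition}\label{prop:key}
For every $k\geq0$ and $R\geq2\rho$, any two distinct points of $\partial X_k$ are separated by an $R$-aperiodic wall.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cubulated}]
We use the criterion of Bergeron--Wise \cite[Theorem 1.4]{BW}. It implies that a hyperbolic group acts properly and cocompactly on a CAT(0) cube complex if the following holds: for any distinct boundary points $\xi,\eta$ there is a quasi-convex codimension-$1$ subgroup $H$ such that the complement of its limit set is a disjoint union of two $H$-invariant open sets, one containing $\xi$ and the other $\eta$.

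Let $G_k$ be as in Theorem~\ref{thm:DG}, so that $\partial G_k=\partial X_k$. Take a wall $(W,f,H)$ separating $\xi$ and $\eta$. Then $H$ is quasi-convex and has the same limit set as $W$, and the values of $f$ give the two open sets. Map a Cayley graph of $G_k$ equivariantly to $X_k$. Outside some bounded neighbourhood of $H$ its image misses $W$. Rays to $\xi$ and $\eta$ therefore end in different components of the complement of this neighbourhood, and both rays go arbitrarily far from $H$. So $H$ has codimension $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We use induction on $k$. In the tree $X_0$, take $W$ to be the midpoint of an edge between the two given ends, $f$ the indicator function of one side, and $H$ trivial.

Assume the statement for $X_k$, and use the notation of Section~\ref{sec-cones}. Fix $R\geq2\rho$ and put $R'=\rho R/\lambda$. From any $R'$-aperiodic wall $(W,f,H)$ in $X_k$ we shall construct an $R$-aperiodic wall $(W^*,f^*,H^*)$ in $\bar X$. At the end we choose $W$ so that $W^*$ separates two given points.

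\medskip
\noindent{\bf How $W$ meets the cylinders.}
We regard $W$ as a subset of $X$.

\begin{lemma}\label{lem:old}
The projection of $W$ to any $Y\in\cY$ has diameter at most $1/10$. If $x,x'$ lie on a geodesic of $X$ with endpoints in $W$, then $|x-x'|_{\dot X}\geq\frac12|x-x'|$.
\end{lemma}

\begin{proof}
Measured in $X_k$, some power of $h_Y$ has stable length in $[\rho,2\rho]$. By (H2) and aperiodicity, the projection has diameter at most $140\rho+O(1)$ in $X_k$. In $X$ this is $O(\lambda\rho)$.

Let $w,w'\in W$ be the endpoints of the geodesic, and put $\varphi(z)=\frac12(|z-w|-|z-w'|)$. This function is $1$-Lipschitz on $X$, and by (H2) it varies by at most $1$ on each $Y\in\cY$. So for $y,y'\in Y$,
\[
|\varphi(y)-\varphi(y')|\leq\min\{|y-y'|_Y,1\}\leq2\mu(|y-y'|_Y).
\]
Summing along chains gives $|x-x'|=|\varphi(x)-\varphi(x')|\leq2|x-x'|_{\dot X}$.
\end{proof}

In particular, the ends of $Y\in\cY$ are not limit points of $W$. We say that $W$ \emph{crosses} $Y$ if it separates them; in that case $W$ meets $Y$. A point of $Y$ at distance at least $1$ from $W$ can be joined to an end of $Y$ by a path in $Y$ that misses $W$. This gives:
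\begin{enumerate}
\item[$(*)$] if $y,y'\in Y$ are at distance at least $1$ from $W$, then $f(y)\neq f(y')$ exactly when $W$ crosses $Y$ and $W\cap Y$ lies between $y$ and $y'$.
\end{enumerate}

Let $\cY_W$ be the set of cylinders in $\cY$ that $W$ crosses. The group $H$ acts freely on $\cY_W$, since no non-trivial power of $h_Y$ preserves the bounded set $W\cap Y$. There are finitely many orbits, since $H$ is cobounded on $W$. Choose points $w_Y\in W\cap Y$, for $Y\in\cY_W$, in an $H$-equivariant way.

\medskip
\noindent{\bf A tree of copies of $W$.}
Let $T$ be the tree whose edges $e$ have \emph{types} $\tp(e)\in\cY_W$, with exactly one edge of each type at every vertex. Fix a vertex $o$, and call vertices even or odd according to their distance from $o$.

Let $\Gamma$ be the group of pairs $(\sigma,a)$, where $a\in H$ and $\sigma$ is a parity-preserving automorphism of $T$ with $\tp(\sigma e)=a\tp(e)$ for all $e$. Given $a\in H$ and vertices $u,u'$ of equal parity, exactly one such pair has $\sigma u=u'$. So $\Gamma$ has at most two orbits of vertices, its vertex stabilisers are copies of $H$, and it acts freely on edges with finitely many orbits. By Bass--Serre theory, $\Gamma$ is a finitely generated free group.

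Let $\theta$ be a colouring of $T$, for the moment arbitrary. Define elements $g_u\in G$ by $g_o=1$ and, for an edge $e$ of type $Y$ from $u$ to $u'$,
\begin{equation}\label{eq:gu}
g_{u'}=g_ut_Y^{\,j},\qquad j=\begin{cases}1+\theta(e)&\text{if $u$ is even,}\\-1-\theta(e)&\text{if $u$ is odd.}\end{cases}
\end{equation}
This rule is consistent with reversing $e$. Put $W_u=g_uW$ and $Y_e=g_uY=g_{u'}Y$, and let $v_e$ be the apex over $Y_e$. The map $e\mapsto Y_e$ is a bijection from the edges at $u$ to the cylinders crossed by $W_u$. Let $U\subset\bar X$ be the union of the images of all the $W_u$.

Given $x\in W_u$ and $x'\in W_{u'}$, we join them in $\dot X$ by following the path from $u$ to $u'$ in $T$. For each of its edges $e$, of type $Y$ and leading from $u_1$ to $u_2$, use the two radii from $g_{u_1}w_Y$ to $v_e$ and from $v_e$ to $g_{u_2}w_Y$. Fill the gaps by geodesics of $X$. Each of these has both endpoints in one copy of $W$. We call the image in $\bar X$ a \emph{standard path}, and parametrise it by the lengths of its pieces in $X$ and in the cones. It stays at distance at least $\rho$ from every apex that it does not pass through.

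\begin{lemma}\label{lem:standard}
Standard paths are uniform quasi-geodesics. For distinct edges $e,e'$ of $T$, the apices $\bar v_e,\bar v_{e'}$ are distinct, and only the identity of $\bar G$ fixes both.
\end{lemma}

\begin{proof}
Consider a subpath of length at most $\rho/50$ before it is projected to $\bar X$. If it misses $X$, its image is geodesic by Lemma~\ref{lem:cones}(3). Otherwise the projection preserves the distance $d$ between its endpoints, by Lemma~\ref{lem:cones}(1). The subpath then consists of a radial segment of length $s$, a geodesic of $X$ of length $l$, and a radial segment of length $s'$ in a different cone, where some of these may be trivial. We have $d\geq s+s'$, and Lemma~\ref{lem:old} gives $d\geq l/2-s-s'$. Hence $5d\geq s+l+s'$. Since $\rho$ is large, the local-to-global principle proves the first claim.

The standard path between $\bar v_e$ and $\bar v_{e'}$ has length at least $2\rho$, so these apices are distinct. Let $\bar y$ be the rim point at the end of its first radius. An element fixing both apices moves $\bar y$ by $O(1)$. But every non-trivial subgroup of $\langle\bar h_{Y_e}\rangle$ contains some $\bar h_{Y_e}^{\,j}$ with $n/3\leq j\leq2n/3$, and this element moves $\bar y$ by at least $2\rho-O(1)$.
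\end{proof}

Define the \emph{weight} of a path $(e_0,\dots,e_{N+1})$ in $T$ to be
\[
\sum_{i=0}^N\bigl(2\rho+|w_{\tp(e_i)}-w_{\tp(e_{i+1})}|\bigr).
\]
This is the length of the standard path from $\bar v_{e_0}$ to $\bar v_{e_{N+1}}$. It is $\Gamma$-invariant and independent of $\theta$. Since a bounded set meets finitely many cylinders, only finitely many paths of bounded weight start with a given edge.

\medskip
\noindent{\bf The choice of angles.}
Let $\ell(e,e',e'')$ be the $\bar G$-orbit of the triple
\[
(\bar v_{\tp(e)},\bar v_{\tp(e')},\bar v_{\tp(e'')}).
\]
This is independent of $\theta$, is $\Gamma$-invariant, and satisfies (L2). To check (L1), apply Lemma~\ref{lem:standard} to the edges at $o$. The first two apices have trivial common stabiliser, so together with the orbit they determine the third apex. This apex determines $\tp(e'')$, and hence $e''$.

By Proposition~\ref{prop:colour} we can now fix a colouring $\theta$, invariant under a finite index subgroup $\Gamma'\leq\Gamma$, such that
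\begin{equation}\label{eq:choice}
\text{no path in $T$ of weight at most $\rho R$ is repetitive.}
\end{equation}
For $(\sigma,a)\in\Gamma'$ put $\Phi(\sigma,a)=g_{\sigma u}\,a\,g_u^{-1}$. By \eqref{eq:gu} and the identity $t_{aY}=at_Ya^{-1}$, this element is the same for adjacent vertices $u$, and hence for all $u$. It follows that $\Phi:\Gamma'\to G$ is a homomorphism, and that $\Phi(\sigma,a)$ sends $W_u$ to $W_{\sigma u}$ and $Y_e$ to $Y_{\sigma e}$.

The induced map $\bar\Phi:\Gamma'\to\bar G$ is injective. If $T$ has an edge, this is because $\Gamma$ acts freely on edges and $e\mapsto\bar v_e$ is injective. Otherwise $\Gamma=H$. Since $W\to\bar X$ is a quasi-isometric embedding by Lemma~\ref{lem:standard}, the kernel then has bounded orbits in $X$, so it is finite and hence trivial.

The group $\Gamma'$ has finitely many orbits of vertices, and $\Phi$ maps the stabiliser of $u$ onto a finite index subgroup of $g_uHg_u^{-1}$. So $\bar\Phi(\Gamma')$ acts coboundedly on $U$. Finally, $U$ is quasi-convex, since standard paths stay in a bounded neighbourhood of it.

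\medskip
\noindent{\bf The wall $W^*$.}
Consider the family of walls $\kappa W_u$, indexed by the pairs $(\kappa,u)$ with $\kappa\in K$ and $u$ a vertex of $T$. Their functions are $f_{\kappa,u}=f\circ(\kappa g_u)^{-1}$.

A bounded set $B\subset X$ meets $\kappa W_u$ for only finitely many pairs. Indeed, if $x\in W_u$ and $\kappa x\in B$, then the standard path from a fixed point of $W_o$ to $x$ has bounded length. This leaves finitely many choices of $u$, and for each of them a bounded set of points $x$. Properness then leaves finitely many choices of $\kappa$. So for $x,y\in X$ the sum
\[
\omega(x,y)=\sum_{(\kappa,u)}\bigl(f_{\kappa,u}(y)-f_{\kappa,u}(x)\bigr)\in\Z/2
\]
has finitely many non-zero terms, and $\omega(x,y)+\omega(y,z)=\omega(x,z)$.

Since $K$ is normal and $f$ is $H$-invariant, the group $K\Phi(\Gamma')$ permutes the indexed family $(f_{\kappa,u})$. It therefore preserves $\omega$. Hence $\chi(g)=\omega(x,gx)$ is independent of $x$, and defines a homomorphism $\chi:K\Phi(\Gamma')\to\Z/2$.

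\begin{lemma}\label{lem:parity}
The homomorphism $\chi$ vanishes on $K$.
\end{lemma}

\begin{proof}
Let $y\in Y\in\cY$. Group the terms of $\omega(y,h_Y^ny)$ into orbits of $\langle h_Y^n\rangle$, which acts on the pairs $(\kappa,u)$ by left multiplication on $\kappa$. The sum over the orbit of $(\kappa,u)$ telescopes to the difference of the values of $f_{\kappa,u}$ at the two ends of $Y$. So $\chi(h_Y^n)$ is the parity of the finite number of orbits for which $\kappa W_u$ crosses $Y$.

Now $\kappa W_u$ crosses $Y$ exactly when $Y=\kappa Y_e$ for an edge $e$ at $u$, and this edge is unique. Replacing $u$ by the other endpoint of $e$ gives an involution without fixed points on the set of these orbits. Thus $\chi(h_Y^n)=0$.
\end{proof}

Fix $x_0\in X$ and put $f^*(x)=\omega(x_0,x)$ for $x\in X$. This function is invariant under $\ker\chi$. It is constant along every path of $X$ whose image misses $U$. Extend it to $\dot X$ by $f^*(y,r)=f^*(y)$ for $r>0$. At $v_Y$, use the value of $f^*$ on $Y$ if this is constant, and $0$ otherwise. By Lemma~\ref{lem:parity}, $f^*$ descends to $\bar X$.

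Let $W^*$ be the open $3\rho$-neighbourhood of $U$, and let $H^*=\bar\Phi(\ker(\chi\circ\Phi))$. Suppose that $\bar z\notin W^*$, and consider a chain in $\dot X$ of length less than $\rho$ starting at $z$. Each of its steps lies on a geodesic of $X$ or in a cone. These geodesics and cones lie within distance less than $3\rho$ of $z$, so they miss all the $\kappa W_u$, and $f^*$ is constant on each. Thus $f^*$ is constant near $\bar z$. Together with the properties of $\bar\Phi$ and $U$ above, this shows that $(W^*,f^*,H^*)$ is a wall in $\bar X$.

\begin{lemma}\label{lem:aperiodic}
The wall $W^*$ is $R$-aperiodic.
\end{lemma}

\begin{proof}
Suppose that a geodesic $\beta$ with endpoints in $W^*$ has a repetition of period $\tau\in[\rho,R]$, given by $\bar g\in\bar G$. Write $I_r=[-r\rho,20\tau+r\rho]$. We may assume that the interval of the repetition is $I_{50}$. Let $\alpha$ be a standard path whose endpoints are within $3\rho$ of those of $\beta$. By Lemma~\ref{lem:standard} there is a map $\psi:I_{40}\to\R$ with $|\beta(s)-\alpha(\psi(s))|=O(1)$ and
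\begin{equation}\label{eq:psi}
s'-s-O(1)\leq\psi(s')-\psi(s)\leq O(s'-s+1)\qquad\text{for }s\leq s'.
\end{equation}

\smallskip
\emph{Case A: some apex lies within $\rho/2$ of $\beta(I_{30})$.}
An apex within $\rho/2$ of $\beta(I_{35})$ is at distance less than $\rho$ from $\alpha$, so it lies on $\alpha$. It is therefore within $O(1)$ of some $\beta(s)$, and we call $s$ its time. Since apices are $2\rho$ apart, their times order them as $\alpha$ does. If an apex has time $s$, and both $s$ and $s\pm\tau$ lie in $I_{35}$, then its image under $\bar g^{\pm1}$ is an apex on $\alpha$ with time $s\pm\tau+O(1)$.

The given apex has a time $s\in I_{31}$, and $s+\tau\Z$ has at least $20$ terms in $I_{31}$. Taking $15$ consecutive terms that include $s$, we find apices $\bar v,\bar g\bar v,\dots,\bar g^{14}\bar v$ on $\alpha$ with times in $I_{32}$. The element $\bar g$ maps the apices of $\alpha$ from $\bar v$ to $\bar g^{13}\bar v$ onto those from $\bar g\bar v$ to $\bar g^{14}\bar v$, bijectively and in order. Hence there are $p\geq1$ and a path $(e_0,\dots,e_{14p})$ in $T$ whose apices $\bar v_i=\bar v_{e_i}$ satisfy
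\[
\bar g\bar v_i=\bar v_{i+p}\qquad(0\leq i\leq13p).
\]
By Lemma~\ref{lem:standard} this path has weight $O(\tau)$, which is at most $\rho R$.

Let $t_i=t_{Y_{e_i}}$, so that $\bar g\bar t_i\bar g^{-1}=\bar t_{i+p}$. The path $\alpha$ enters the cone at $\bar v_i$ at a rim point $\bar x_i$, and leaves it at $\bar t_i^{\,j_i}\bar x_i$. Here $j_i\in\{\pm1,\pm2\}$ is the exponent in \eqref{eq:gu}. Let $1\leq i\leq13p-1$. Compare $\alpha$ and $\bar g\alpha$ between $\bar v_{i+p-1}$ and $\bar v_{i+p}$, and again between $\bar v_{i+p}$ and $\bar v_{i+p+1}$. Their entry points at $\bar v_{i+p}$ are $O(1)$ apart, and so are their exit points. Thus $\bar t_{i+p}^{\,j_i-j_{i+p}}$ moves $\bar x_{i+p}$ by $O(1)$. By Lemma~\ref{lem:cones}(3) we get $j_i=j_{i+p}$, and in particular $\theta(e_i)=\theta(e_{i+p})$.

Let $u$ be the vertex between $e_{i-1}$ and $e_i$. By \eqref{eq:gu}, the element $\bar g_u$ sends the triple defining $\ell_i=\ell(e_{i-1},e_i,e_{i+1})$ to
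\[
(\bar v_{i-1},\ \bar v_i,\ \bar t_i^{\,-j_i}\bar v_{i+1}).
\]
Since $j_i=j_{i+p}$, the element $\bar g$ sends this to the corresponding triple for $i+p$. So $\ell_i=\ell_{i+p}$. As $14p-1\geq12p$, our path is repetitive, contradicting \eqref{eq:choice}.

\smallskip
\emph{Case B: no apex lies within $\rho/2$ of $\beta(I_{30})$.}
Then the part of $\alpha$ following $\beta(I_{30})$ contains no apex. So the part following $\beta(I_{20})$ is contained in the image of a single geodesic $\gamma$ of $X$ with endpoints in some $W_u$. Parametrise $\gamma$ compatibly with $\alpha$. By Lemma~\ref{lem:cones}(2) and \eqref{eq:psi}, there is a lift $g\in G$ of $\bar g$ with
\[
|g\gamma(\psi(s))-\gamma(\psi(s+\tau))|=O(1)\qquad\text{for }s\in[-20\rho,19\tau+20\rho].
\]
Put $a=\psi(-10\rho)$ and $b=\psi(19\tau+10\rho)$. By (H1), rescaled to $X$, there is $\tau'$ with
\[
|g\gamma(s)-\gamma(s+\tau')|\leq\lambda D\qquad\text{for }s\in[a,b].
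\]
Comparing the two estimates gives $\psi(s+\tau)-\psi(s)=\tau'+O(1)$ for $s\in[0,19\tau]$. By \eqref{eq:psi}, it follows that $\rho/2\leq\tau'\leq\rho R$, and that
\[
(b+\tau')-a\geq20\tau'+20\rho-O(1)\geq20\tau'+100\lambda\rho.
\]
So in $X_k$ the geodesic $\gamma$ has a repetition of period $\tau'/\lambda\in[\rho,R']$. This contradicts the $R'$-aperiodicity of $W_u$.
\end{proof}

It remains to choose $W$ so that $W^*$ separates two given distinct points $\xi,\eta\in\partial\bar X$. Let $\beta$ be a geodesic line joining them. There are two cases, depending on a large constant $c=O(1)$ that is fixed in the course of the first.

\medskip
\noindent{\bf Separating a line that goes deep into a cone.}
Suppose that $\beta$ passes within $\rho-c$ of an apex $\bar v=\bar v_Y$. In this case all terms $O(1)$ are independent of $c$. Call $z,z'\in\bar X\cup\partial\bar X$ \emph{aligned} if $(z|z')_{\bar v}\geq\rho-O(1)$. By hyperbolicity this relation is transitive, up to increasing the constant. Any two points of a cone with apex $\bar v'\neq\bar v$ are aligned, since each such point $z$ satisfies $(z|\bar v')_{\bar v}\geq\rho$.

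On a geodesic ray from $\bar v$ to $\xi$, take the points at distances $\rho-1,\rho,\rho+1,\dots$ from $\bar v$. Push those that lie in cones out to the rim along a radius. The first point goes to some $\bar y_\xi$ with $y_\xi\in Y$. Two consecutive points of the new sequence are either at most $3$ apart, or lie on the rim of a common cone with apex other than $\bar v$. Join them by the image of a path in $X$ of length $O(1)$, using Lemma~\ref{lem:cones}(2), or by a path in that rim. We obtain a path $\nu_\xi$ in $X$ whose image starts at $\bar y_\xi$, converges to $\xi$, and consists of points aligned with $\xi$. Define $y_\eta$ and $\nu_\eta$ in the same way.

We have $(\xi|\eta)_{\bar v}\leq\rho-c+O(1)$. So if $c$ is large, then $|\bar y_\xi-\bar y_\eta|\geq2c-O(1)\geq c$. After changing lifts and possibly exchanging $\xi$ and $\eta$, we may assume that $y_\eta$ lies ahead of $y_\xi$ on $Y$, by at most $\frac12\|h_Y^n\|+1$. Choose $q\in Y$ between them with $|\bar q-\bar y_\eta|=c/2$. Then $|\bar q-\bar y_\xi|\geq c/2$, and Lemma~\ref{lem:cones}(3) forces $|q-y_\eta|<\pi\sinh\rho$.

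By induction, some $R'$-aperiodic wall $W$ separates the ends of $Y$. Translating by a power of $h_Y$, we may assume that $W\cap Y$ lies within $1$ of $q$. Construct $W^*$ from this wall, and let $e$ be the edge of type $Y$ at $o$. Put $w=w_Y$ and $w'=t_Y^{1+\theta(e)}w$. The points
\[
y_\xi,\quad w,\quad y_\eta,\quad w',\quad h_Y^ny_\xi
\]
occur in this order along $Y$, and the last two gaps exceed $\pi\sinh\rho$. By the choice of $q$ and Lemma~\ref{lem:cones}(3), both $\bar w$ and $\bar w'$ are at distance at least $c/2-1$ from $\bar y_\xi$ and from $\bar y_\eta$.

Every point of $U$ is joined to $\bar v$ by part of a standard path through $\bar w$ or $\bar w'$, so it is aligned with one of these two points. We now fix $c$ so large that hyperbolicity gives
\[
(z|z')_{\bar v}\leq\rho-c/4+O(1)\leq\rho-1\qquad\text{for all }z\in\bar\nu_\xi\cup\bar\nu_\eta,\ z'\in U.
\]
It follows that $\xi$ and $\eta$ are not limit points of $W^*$. Since such $z,z'$ are at distance at least $\rho$ from $\bar v$, it also follows that $\bar\nu_\xi$ and $\bar\nu_\eta$ stay at distance at least $2$ from $U$. Hence $f^*(\eta)-f^*(\xi)=\omega(y_\xi,y_\eta)$.

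By $(*)$, this is the parity of the number of pairs $(\kappa,u)$ such that $\kappa W_u$ crosses $Y$ between $y_\xi$ and $y_\eta$. If $\kappa W_u$ crosses $Y$, then $Y=\kappa Y_{e'}$ for an edge $e'$ at $u$. Lemma~\ref{lem:standard} gives $e'=e$, and so $\kappa\in\langle h_Y^n\rangle$. The crossings are therefore at the points $h_Y^{ni}w$ and $h_Y^{ni}w'$, $i\in\Z$, with one pair for each point. Only $w$ lies between $y_\xi$ and $y_\eta$. Thus $W^*$ separates $\xi$ and $\eta$.

\medskip
\noindent{\bf Separating the remaining lines.}
Now suppose that $\beta$ stays at distance more than $\rho-c$ from every apex. Then it lies within $c=O(1)$ of the image of $X$. Using Lemma~\ref{lem:cones}(2), successively choose points $x_i\in X$, $i\in\Z$, such that $|\bar x_i-\beta(i)|$ and $|x_i-x_{i+1}|$ are $O(1)$. Join them by geodesics to get an $O(1)$-Lipschitz path $\nu:\R\to X$. Its image $\bar\nu$ is a uniform quasi-geodesic joining $\xi$ to $\eta$. Since $X\to\bar X$ is $1$-Lipschitz, $\nu$ is a quasi-geodesic too.

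By induction, some $R'$-aperiodic wall $W$ separates the ends of $\nu$. We may assume that $\nu(0)\in W$. Construct $W^*$ from this wall.

We claim that $\kappa W_u$ meets $\nu$ only if $(\kappa,u)=(1,o)$. Suppose that $\kappa x=\nu(s)$ with $x\in W_u$. The standard path from $\nu(0)\in W_o$ to $x$ has the same endpoints as a subpath of $\bar\nu$, so it follows this subpath at distance $O(1)$. It therefore contains no apex, which means that $u=o$. Lemma~\ref{lem:cones}(2), applied along the two paths, gives $|x-\nu(s)|=O(1)$. So $\kappa=1$ by Theorem~\ref{thm:DG}(4).

Next, suppose that $\xi$ or $\eta$ is a limit point of $U$, say the one corresponding to $s\to+\infty$. Then there are standard paths starting at $\nu(0)\in W_o$ that follow $\bar\nu|_{[0,\infty)}$ at distance $O(1)$ for arbitrarily long. Given $s>0$, take one that does so until far beyond $\bar\nu(s)$. It meets no apex in this range, so the part following $\bar\nu|_{[0,s]}$ belongs to its first piece. This piece is the image of a geodesic $\gamma$ of $X$ with endpoints in $W$. By Lemma~\ref{lem:cones}(2), $\nu(s)$ lies within $O(1)$ of $\gamma$. Since $W$ is quasi-convex, the whole ray $\nu|_{[0,\infty)}$ stays at bounded distance from $W$. This contradicts the choice of $W$.

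Thus neither $\xi$ nor $\eta$ is a limit point of $W^*$. By the claim, for large $s$ we have
\[
f^*(\eta)-f^*(\xi)=\omega(\nu(-s),\nu(s))=f(\nu(s))-f(\nu(-s))=1.
\]
So $W^*$ separates $\xi$ and $\eta$. In both cases $W^*$ is $R$-aperiodic by Lemma~\ref{lem:aperiodic}, which completes the induction.
\end{proof}

\end{document}
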